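\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Leapfrogging on arbitrary time intervals]{Leapfrogging of vortex rings with general cores on arbitrary time intervals}
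\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ coaxial vortex rings of thickness $\eps$ in the axisymmetric Euler equations, at the mutual distance $|\ln\eps|^{-1/2}$ where leapfrogging takes place. For cores of arbitrary shape, Donati, Hientzsch, Lacave and Miot justified the leapfrogging dynamics during a fraction of a period. We justify it on every bounded time interval and for every initial configuration, with the optimal precision on the positions of the rings. Two rings are shown to pass through each other at least $c|\ln\eps|^{1/2}$ times, and at least $\eps^{-\alpha}$ times, for any $\alpha<1/4$, if their cores are radially non-increasing. We also bound from below the time needed for a tail to form. The proofs combine the conservation of energy and impulse with a barrier argument, and do not require the supports of the rings to stay apart.
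\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interaction of thin coaxial vortex rings in an ideal fluid over many periods of their relative motion. A ring of radius $r$, thickness $\eps$ and circulation $\gamma$ travels along its axis at a speed close to $\gamma|\ln\eps|/(4\pi r)$. Helmholtz \cite{Helm} observed that two rings change each other's radius, hence each other's speed, in such a way that each in turn slips through the other. The interaction and the differences of speed are in balance when the distance between the rings is of order $|\ln\eps|^{-1/2}$. One period then lasts for a time of order $|\ln\eps|^{-1}$.

On this time scale, the potential vorticity of an axisymmetric flow without swirl solves
\begin{equation}\label{eq:euler}
\partial_t\omega^\eps+\frac1{|\ln\eps|}u^\eps\cdot\nabla\omega^\eps=0,\qquad \div(x_ru^\eps)=0,\qquad \curl u^\eps=x_r\omega^\eps
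\end{equation}
in the half-plane $\R^2_+=\{x=(x_z,x_r):x_r>0\}$. We write $e_z=(1,0)$, $e_r=(0,1)$ and $x^\perp=(-x_r,x_z)$. The \emph{leapfrogging conjecture}, as formulated by Donati, Hientzsch, Lacave and Miot \cite[Conjecture 1]{DHLM}, states that $N$ concentrated blobs of circulation $\gamma$, placed at such distances, remain concentrated around the solution of
\begin{equation}\label{eq:X}
\frac{\mathrm d X_i^\eps}{\mathrm dt}=\frac{\gamma}{4\pi X^\eps_{i,r}}e_z+\frac{\gamma}{2\pi|\ln\eps|}\sum_{j\ne i}\frac{(X_i^\eps-X_j^\eps)^\perp}{|X_i^\eps-X_j^\eps|^2},\qquad X_i^\eps(0)=X_{i,0}^\eps .
\end{equation}
They prove it up to a small time $T_0$, for rings of pairwise different radii. Their argument keeps the blobs in disjoint strips parallel to the axis. It therefore stops before two rings reach the same radius and exchange their roles. In \cite[Remark 1.3]{DHLM} they raise the problem of longer times, for which a ring may run into the tail of another one.

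We prove the conjecture for the same class of blobs, on any bounded time interval and with no condition on the radii.

\subsection{Main results}

Let $X^*=(z^*,r^*)\in\R^2_+$, let $Y_{1,0},\dots,Y_{N,0}\in\R^2$ be pairwise distinct, and let $\gamma,M_0>0$. Negative circulations reduce to this case by a reflection in $z$. We set $X_{i,0}^\eps=X^*+|\ln\eps|^{-1/2}Y_{i,0}$ and consider initial data such that
\begin{equation}\label{hyp}
\omega_0^\eps=\sum_{i=1}^N\omega_{i,0}^\eps,\qquad \supp\omega^\eps_{i,0}\subset B(X_{i,0}^\eps,\eps),\qquad 0\le\omega_{i,0}^\eps\le\frac{M_0}{\eps^2},\qquad \int x_r\omega_{i,0}^\eps\dd x=\gamma .
\end{equation}
We denote by $\omega_i^\eps(t)$ the transport of $\omega_{i,0}^\eps$ by the flow. The rings turn out to travel slightly faster than \eqref{eq:X} predicts, and we introduce
\[
Z_i^\eps(t)=X_i^\eps(t)+\frac{(N-1)\gamma}{8\pi r^*}\,\frac{\ln|\ln\eps|}{|\ln\eps|}\,t\,e_z .
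\]

\begin{theorem}\label{thm:main}
Let $T>0$ be arbitrary. There exist $C,\eps_0>0$, depending only on $T$, $X^*$, $(Y_{i,0})$, $\gamma$ and $M_0$, such that for $\eps\in(0,\eps_0]$ the solution of \eqref{eq:X} exists on $[0,T]$, and the following holds for every datum satisfying \eqref{hyp}, every $t\in[0,T]$ and every $i$.
\begin{enumerate}[(i)]
\item Weak localization:
\[
\int_{\R^2_+\setminus B\left(Z_i^\eps(t),\frac{C}{|\ln\eps|}\right)}x_r\omega_i^\eps(t,x)\dd x\le\frac C{|\ln\eps|}.
\]
Moreover the core keeps a thickness of order $\eps$: for some point $q_i^\eps(t)\in B(Z_i^\eps(t),C/|\ln\eps|)$,
\[
\int\ln\Big(1+\frac{|x-q_i^\eps(t)|}{\eps}\Big)x_r\omega_i^\eps(t,x)\dd x\le C .
\]
\item Strong localization along the trajectories:
\[
\supp\omega^\eps(t)\subset\bigcup_{j=1}^N\ \bigcup_{0\le s\le t}B\Big(X_j^\eps(s),C\frac{\ln|\ln\eps|}{|\ln\eps|}\Big).
\]
\end{enumerate}
\end{theorem}

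In \cite[Theorem 1.1]{DHLM}, the ball in (i) is centered at $X_i^\eps(t)$, and both its radius and the mass outside it are $\cO(\ln|\ln\eps|/|\ln\eps|)$. By (i), this radius cannot be improved for $N\ge2$ unless the center is moved. The radius $C/|\ln\eps|$ is optimal in general, because the shape of the core affects the position at this order, see Remark~\ref{rem:sharp}. In (ii), the strips of width $|\ln\eps|^{-1/2}$ of \cite{DHLM} are replaced by much thinner tubes.

Property (ii) still allows a ring to leave a tail behind. Our second result bounds from below the time this takes. Let
\begin{equation}\label{def:D}
\cW(\sigma)=\iint\ln\frac{\eps}{|x-y|}\,\sigma(x)\sigma(y)\dd x\dd y,\qquad \cD^\eps=\max_i\big(\cW(\sigma_i^*)-\cW(\sigma_i)\big),
\end{equation}
where $\sigma_i=\omega_{i,0}^\eps/\|\omega_{i,0}^\eps\|_{L^1}$ and $\sigma_i^*$ is its symmetric decreasing rearrangement in $\R^2$. The \emph{energy defect} $\cD^\eps$ is non-negative. Under \eqref{hyp} it is bounded, for small $\eps$, by a constant depending only on $M_0r^*/\gamma$. It vanishes when each blob is radially non-increasing around some point, for instance for circular patches.

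\begin{theorem}\label{thm:tail}
There is an absolute constant $c_0>0$ with the following property. In the setting of Theorem~\ref{thm:main}, assume that $\gamma T\cD^\eps\le c_0(r^*)^2$. Then, for $\eps_0$ small enough, all $t\in[0,T]$ and all $i$,
\[
\diam\supp\omega_i^\eps(t)\le\frac{r^*}{|\ln\eps|}\qquad\text{and}\qquad\supp\omega_i^\eps(t)\subset B\Big(Z_i^\eps(t),\frac{C}{|\ln\eps|}\Big).
\]
\end{theorem}

Thus every datum satisfying \eqref{hyp} stays confined in both directions up to a time independent of $\eps$ and of $(Y_{i,0})$, whereas the axial confinement in \cite{DHLM} is of order one. If $\cD^\eps\to0$, this holds on every bounded interval. Theorems~\ref{thm:main} and~\ref{thm:tail} together contain \cite[Theorem 1.1]{DHLM}.

\subsection{The limiting system}

In the frame moving at speed $\gamma/(4\pi r^*)$, and after a dilation by $|\ln\eps|^{1/2}$, System~\eqref{eq:X} converges to
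\begin{equation}\label{eq:Y}
\frac{\mathrm d\widetilde Y_i}{\mathrm dt}=\frac\gamma{2\pi}\sum_{j\ne i}\frac{(\widetilde Y_i-\widetilde Y_j)^\perp}{|\widetilde Y_i-\widetilde Y_j|^2}-\frac{\gamma}{4\pi(r^*)^2}\widetilde Y_{i,r}e_z,\qquad\widetilde Y_i(0)=Y_{i,0}.
\end{equation}
The solution is global and has no collision \cite[Appendix C.1]{DHLM}. Indeed, $\sum|\widetilde Y_i|^2$ grows at most exponentially, and $\sum_{i\ne j}\ln|\widetilde Y_i-\widetilde Y_j|+\frac12(r^*)^{-2}\sum\widetilde Y_{i,r}^2$ is conserved.

For $N=2$, the sum $\widetilde Y_{1,r}+\widetilde Y_{2,r}$ is constant, and $\widetilde Y_1-\widetilde Y_2$ runs periodically along a level curve $\mathcal C$ of $2\ln|Y|+Y_r^2/(2r^*)^2$, which surrounds the origin. We say that two $C^1$ curves $p_1,p_2$ \emph{leapfrog with parameters $(\delta,C)$} if $|\ln\eps|^{1/2}(p_1-p_2)$ stays within distance $\delta$ of $\mathcal C$ and turns around the origin with an angular velocity in $[C^{-1},C]$. Each half turn is a passage of one ring through the other. For two rings we can follow a diverging number of passages.

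\begin{theorem}\label{thm:two}
Let $N=2$, $\delta>0$ and $0<\alpha<\kappa\le1/4$. There exist $c,C,\eps_0>0$, depending only on these parameters and on $X^*$, $(Y_{i,0})$, $\gamma$, $M_0$, such that the following holds for $\eps\in(0,\eps_0]$ and every datum satisfying \eqref{hyp}.
\begin{enumerate}[(i)]
\item On $[0,c|\ln\eps|^{1/2}]$ there are curves $p_1,p_2$ which leapfrog with parameters $(\delta,C)$ and satisfy
\[
\int_{\R^2_+\setminus B(p_i(t),C|\ln\eps|^{-2})}x_r\omega_i^\eps(t,x)\dd x\le C\frac{1+t}{|\ln\eps|}.
\]
\item If $\cD^\eps\le\eps^{3\kappa}$, then on $[0,\eps^{-\alpha}]$ there are curves $p_1,p_2$ which leapfrog with parameters $(\delta,C)$ and satisfy $\supp\omega_i^\eps(t)\subset B(p_i(t),r^*\eps^\kappa)$.
\end{enumerate}
\end{theorem}

\subsection{Survey of previous results and outlook}

The motion of one ring with a general core was derived by Benedetto, Caglioti and Marchioro \cite{BCM00}. Guo, Jeong and Zhao \cite{GJZ} recently extended it to all times, with a mass $\cO(1/|\ln\eps|)$ outside the core. They also proved that a tail does form when the support has an area larger than a constant times $|\ln\eps|^{-2}$, a situation excluded by \eqref{hyp}. Butt\`a, Cavallaro and Marchioro treated several rings at distances of order one \cite{BCM22}, and a leapfrogging regime with rings of large radius \cite{BCM25} which differs from the present one, see \cite[Appendix B]{DHLM}.

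In the present regime, D\'avila, del Pino, Musso and Wei \cite{DDMW} constructed particular smooth solutions which leapfrog on a given bounded interval, and Garc\'ia, Hassainia and Hmidi \cite{GHH} constructed time-periodic ones. Jerrard and Smets \cite{JS} derived \eqref{eq:Y} from the Gross--Pitaevskii equation. To our knowledge, \cite{DHLM} is the only earlier result for general data in this regime, and the axial confinement of Theorem~\ref{thm:tail} is new even for one ring. For nearly circular planar vortices, confinement during a negative power of $\eps$ is due to Meyer \cite{Meyer}. Theorem~\ref{thm:two}(ii) is a counterpart for rings.

One natural question remains open. We do not know whether Theorem~\ref{thm:tail} holds without the condition on $T\cD^\eps$, that is, whether a datum satisfying \eqref{hyp} can actually shed a tail in bounded time. Theorem~\ref{thm:main} shows that such a tail would be light and thin, and would not disturb the motion. We do not claim that the time scales in Theorem~\ref{thm:two} are optimal.

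\subsection{Strategy of the proof}

Let $L=|\ln\eps|$. Unlike \cite{DHLM}, we obtain the weak localization without knowing that the supports are apart, by working with the total vorticity. Concentration is deduced from the energy $E$, an idea going back to Turkington \cite{Tur}, combined with the impulse $P$, as was done for one ring in \cite{BCM00,GJZ}. An excess energy plays a similar part in \cite{JS}. In suitable units, $E-\frac L2P$ depends on the positions of the rings only at order one, while removing a mass $m$ from the cores lowers it by an amount of order $mL$. Hence $m=\cO(1/L)$.

This argument breaks down if one core absorbs a mass much larger than $L^{-1/2}$ from another, because such a transfer increases the energy. To rule this out, we measure the circulation of each ring with a cutoff function which is constant on the closed streamlines surrounding the core at distance $1/L$. The flux through these streamlines is then only $\cO(1/L)$ per period.

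Individual fluid particles are controlled by a barrier argument, Proposition~\ref{prop:barrier}, which replaces the iteration of Marchioro and Pulvirenti \cite{MP} and its refinements in \cite{BCM25,DHLM}. The barrier is pushed by the nearby vorticity, fast enough that no particle can overtake it, and a logarithmic potential bounds the distance it travels. It may be placed inside the support, which allows us to show that the blobs do not trade their particles. A different way to bound the support without logarithmic loss, based on moments of high order, was recently found in the plane by Cao, Fan and Wang \cite{CFW}.

For Theorems~\ref{thm:tail} and~\ref{thm:two}(ii) the barrier is a closed streamline. Here we borrow two ideas from \cite{Meyer}: the energy defect controls the vorticity far from the core, and the distance to the core should be measured with the relative stream function. The additional difficulties are the fast translation of the rings and the stretching of their cores.

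\subsection{Organization of the paper}

Section~\ref{sec:WP} fixes the normalization and collects estimates on the Biot--Savart law. Section~\ref{sec:barrier} contains the barrier argument. The weak localization is proved in Section~\ref{sec:weak}, and the trajectories are identified in Section~\ref{sec:motion}, which gives Theorems~\ref{thm:main}(i) and~\ref{thm:two}(i). The statements on the supports are proved in Section~\ref{sec:strong}.

\section{Well-posedness and Biot--Savart law}\label{sec:WP}

\subsection{Well-posedness and normalization}

For a bounded datum with compact support in $\R^2_+$, System~\eqref{eq:euler} has a unique global weak solution, see \cite{UY} and \cite[Section 2.2]{DHLM}. The velocity is given by the axisymmetric Biot--Savart law. It is continuous, and on bounded time intervals it is bounded and log-Lipschitz in space. Its flow $\Phi_t$ preserves the measure $x_r\dd x$ and transports $\omega^\eps$, whose support stays compact in $\R^2_+$.

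From now on $L=|\ln\eps|$, and we use the variables $(x-z^*e_z)/r^*$ and $\gamma t/(2\pi(r^*)^2L)$, still denoted by $x$ and $t$. This amounts to taking $X^*=e_r$ and $\gamma=2\pi$, and to returning to the \emph{unscaled time}. After renaming $\gamma T/(2\pi(r^*)^2)$ as $T$, the time interval of Theorem~\ref{thm:main} becomes $[0,T/L]$. The defect $\cD^\eps$ is unchanged. We drop most superscripts $\eps$. A dot denotes the derivative in $t$ and, for functions of time, a prime denotes the derivative in $\tau=Lt$. With $K(x)=x^\perp/|x|^2$, we have
\begin{gather}
\dot X_i=\frac L{2X_{i,r}}e_z+\sum_{j\ne i}K(X_i-X_j),\qquad Z_i=X_i+\frac{N-1}4(\ln L)\,t\,e_z,\notag\\
\widetilde Y_i'=\sum_{j\ne i}K(\widetilde Y_i-\widetilde Y_j)-\frac12\widetilde Y_{i,r}e_z.\label{eq:Yn}
\end{gather}

Let $\mu_i(t)$ be the probability measure proportional to $x_r\omega_i(t,x)\dd x$, and let $\mu=\sum\mu_i$. These measures are pushed forward by $\Phi_t$, and we identify them with their densities. There is a constant $M$ such that $\supp\mu_i(0)\subset B(X_{i,0},M\eps)$ and such that the density of $\mu(t)$ is at most $M\eps^{-2}$ in the strip
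\[
S=\{1/2\le x_r\le2\}.
\]
The Biot--Savart law reads
\begin{gather*}
u(t,x)=\int k(x,y)\dd\mu(y),\qquad k=-\frac1{x_r}\nabla_x^\perp G,\\
G(x,y)=\sqrt{x_ry_r}\,F\Big(\frac{|x-y|^2}{x_ry_r}\Big),\qquad F(s)=\int_0^{\pi/2}\frac{\cos2\theta\dd\theta}{\sqrt{\sin^2\theta+s/4}}.
\end{gather*}
The energy and the impulse
\[
E=\iint G(x,y)\dd\mu(x)\dd\mu(y),\qquad P=\int x_r^2\dd\mu
\]
are conserved. This is seen by differentiating along the flow: $u(x)$ is orthogonal to $\int\nabla_xG(x,y)\dd\mu(y)$, and $\partial_{x_z}G$ is antisymmetric.

Throughout the proofs $\eps$ is small enough. The constants $C$ and $\cO(\cdot)$ may depend on $N$, $M$, the parameter $\Lambda$ introduced in Section~\ref{sec:weak}, and on $T$ when $T$ has been fixed. They never depend on $\eps$, $t$ or the particular datum. The notations $C_*$ and $\cO_*(\cdot)$ are reserved for absolute constants.

\subsection{Expansion of the Biot--Savart law}

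We write $\zeta=x-y$ and $g(\zeta)=\ln_+(1/|\zeta|)$.

\begin{lemma}\label{lem:kernel}
For $x,y\in S$ with $0<|\zeta|\le1/2$,
\begin{align}
G(x,y)&=x_r\Big(\ln\frac{8x_r}{|\zeta|}-2\Big)+\cO_*(|\zeta|g(\zeta)),\label{eq:G}\\
\nabla_xG(x,y)&=\frac{G+G_1}{2x_r}e_r-G_1\frac{\zeta}{|\zeta|^2},\label{eq:dG}\\
k(x,y)&=\sqrt{\frac{y_r}{x_r}}K(\zeta)+\frac1{2x_r}\Big(\ln\frac{8x_r}{|\zeta|}-1\Big)e_z+\cO_*(|\zeta|g(\zeta)),\label{eq:k}
\end{align}
where $G_1(x,y)=\sqrt{x_ry_r}+\cO_*(|\zeta|^2g(\zeta))$ is symmetric. Moreover,
\begin{equation}\label{eq:der}
|\nabla_{x,y}^nG|+|\nabla_{x,y}^{n-1}k|\le C_*|\zeta|^{-n},\qquad n=1,2,3.
\end{equation}
For all $x\ne y$ in $S$,
\begin{equation}\label{eq:rough}
G(x,y)=x_rg(\zeta)+\cO_*(1),\qquad k(x,y)=K(\zeta)+\frac{g(\zeta)}{2x_r}e_z+\cO_*(1).
\end{equation}
\end{lemma}

\begin{proof}
As $s\to0$ one has $F(s)=\ln(8/\sqrt s)-2+\cO_*(s|\ln s|)$ and $F'(s)=-1/(2s)+\cO_*(|\ln s|)$, see \cite[Section 2]{FS} and \cite[Lemma 2.1]{GS}. This gives \eqref{eq:G}. Differentiating $G$ gives \eqref{eq:dG} for all $x\ne y$, with $G_1=-2\sqrt{x_ry_r}\,sF'(s)$ and $s=|\zeta|^2/(x_ry_r)$. Since $e_r^\perp=-e_z$, \eqref{eq:k} follows. The integral defining $F$ shows that $|F(s)|\le\pi/\sqrt s$ and $|F^{(n)}(s)|\le C_*s^{-n}$ for $n=1,2,3$. This gives \eqref{eq:der}, and shows that $G$ and $k$ are bounded for $|\zeta|\ge1/2$. Hence \eqref{eq:rough} holds.
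\end{proof}

Let $0\le\nu\le\mu(t)$ be supported in $S$, with mass $|\nu|$. The bound on the density gives
\begin{equation}\label{eq:pot}
\int\ln_+\frac{\eps}{|x-y|}\dd\nu(y)\le C,\qquad g*\nu\le2L|\nu|+C\eps^2,
\end{equation}
where the second inequality uses $g(\zeta)\le2L+\ln_+(\eps^2/|\zeta|)$. We also use the classical symmetrization
\begin{equation}\label{eq:sym}
\int\varphi\,(K*\nu)\dd\nu=\frac12\iint\big(\varphi(x)-\varphi(y)\big)K(x-y)\dd\nu(x)\dd\nu(y),
\end{equation}
in which the integrand is bounded by the Lipschitz constant of $\varphi$.

\section{A barrier for the fluid particles}\label{sec:barrier}

We call \emph{particle} a trajectory $x(t)=\Phi_t(x_0)$ with $x_0\in\supp\mu(0)$. The next proposition shows that the singular field of a small amount of non-negative vorticity cannot carry a particle across a layer of width $\ell$ in a short time.

\begin{proposition}\label{prop:barrier}
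Let $I=[s,s']$ be an interval on which $\supp\mu\subset S$. Let $\ell\in[\eps,1]$, $m\ge\eps$, $\Delta\ge0$, and let $w\ge0$ be continuous on $I$. Let $\phi\in C^1(I\times\R^2)$ be such that $|\nabla\phi|\le1$ and $\nabla\phi(t,\cdot)$ is $\ell^{-1}$-Lipschitz, and set
\[
\Sigma_t=\{x\in\supp\mu(t):-\ell\le\phi(t,x)\le2\ell\}.
\]
Assume that for each $t\in I$:
\begin{enumerate}[(a)]
\item there is a measure $0\le\nu\le\mu(t)$ with $|\nu|\le m$, equal to $\mu(t)$ on $\Sigma_t$, such that
\[
\partial_t\phi+(u-K*\nu)\cdot\nabla\phi\le w(t)\quad\text{on }\Sigma_t;
\]
\item $\mu(s)(\{\phi(s,\cdot)>-\ell\})-\mu(t)(\{\phi(t,\cdot)\ge2\ell\})\le\Delta$.
\end{enumerate}
Assume finally that
\begin{equation}\label{eq:cond}
\int_Iw\dd t+\frac{4m|I|}{\ell}+6\sqrt{L\Delta|I|}<\ell .
\end{equation}
Then there is a function $\beta:I\to[0,\ell)$ with $\beta(s)=0$ such that a particle which satisfies $\phi(t,x(t))\le\beta(t)$ at some time does so at all later times of $I$.
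\end{proposition}

\begin{proof}
Let
\[
f(a)=\frac1{\min(\ell,\max(\eps^4,|a|))},\qquad H(a)=\int_{-\ell}^a\Big(f-\frac1\ell\Big).
\]
The function $H$ is non-decreasing, vanishes for $a\le-\ell$, and equals $2\ln(\ell/\eps^4)\le8L$ for $a\ge\ell$. Since $1/f$ is $1$-Lipschitz,
\begin{equation}\label{eq:ff}
|H'(a)-H'(b)|\le|a-b|f(a)f(b).
\end{equation}
We define $\beta$ on $I$ by
\[
\dot\beta=w+\frac{2m}\ell+2v,\qquad v=\int H'(\phi(t,x)-\beta)\dd\mu(x),\qquad\beta(s)=0.
\]
The right-hand side is positive, continuous in $t$ and Lipschitz in $\beta$. As long as $\beta\le\ell$, only $\Sigma_t$ contributes to $v$, so that $v=\int H'(\phi-\beta)\dd\nu$ and
\begin{equation}\label{eq:fv}
\int f(\phi-\beta)\dd\nu\le v+\frac m\ell .
\end{equation}

\emph{The barrier stays below $\ell$.} Let $J=\int H(\phi-\beta)\dd\mu$ and $\varphi=H'(\phi-\beta)\nabla\phi$. By \eqref{eq:ff},
\[
\frac{|\varphi(x)-\varphi(y)|}{|x-y|}\le f(\phi(x)-\beta)f(\phi(y)-\beta)+\frac1\ell H'(\phi(y)-\beta).
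\]
As long as $\beta\le\ell$, we deduce from (a), \eqref{eq:sym} and \eqref{eq:fv} that
\[
\dot J\le(w-\dot\beta)v+\int\varphi\cdot(K*\nu)\dd\nu\le-2v^2-\frac{2mv}\ell+\frac12\Big(v+\frac m\ell\Big)^2+\frac{mv}{2\ell}\le-v^2+\frac{m^2}{\ell^2}.
\]
By (b), $J(s)-J(t)\le8L\Delta$. Hence $\int_s^tv^2\le8L\Delta+m^2|I|/\ell^2$, and the Cauchy--Schwarz inequality gives $\int_s^tv\le\sqrt{8L\Delta|I|}+m|I|/\ell$. Thus $\beta(t)$ is at most the left-hand side of \eqref{eq:cond}, and never reaches $\ell$.

\emph{No particle overtakes the barrier.} Suppose that $\phi(t,x)=\beta(t)$ at $x=x(t)$. If $|x-y|\ge\eps^4$, then $|x-y|^{-1}\le f(\phi(t,y)-\beta)$, because $\phi$ is $1$-Lipschitz. Therefore
\[
|K*\nu(x)|\le2\pi M\eps^2+v+\frac m\ell<v+\frac{2m}\ell .
\]
By (a), the derivative of $\phi(t,x(t))-\beta(t)$ is negative whenever this function vanishes. The conclusion follows.
\end{proof}

\begin{corollary}\label{cor:strip}
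There is $t_0>0$, independent of $\eps$, such that $\supp\mu(t)\subset S$ for $t\in[0,t_0]$.
\end{corollary}

\begin{proof}
As long as $\supp\mu\subset S$, apply Proposition~\ref{prop:barrier} with $s=0$, $\ell=1/10$, $\phi=\pm(x_r-1)-2\ell$, $\nu=\mu$, $m=N$ and $\Delta=0$. By \eqref{eq:rough} we may take $w=C$, and \eqref{eq:cond} holds if $|I|\le t_0$ with $t_0$ small. This gives $|x_r-1|\le3/10$ on the support, and we conclude by continuity.
\end{proof}

\section{Weak localization}\label{sec:weak}

A configuration $p=(p_1,\dots,p_N)$ is called \emph{$\Lambda$-admissible} if
\begin{equation}\label{def:adm}
\sqrt L\,|p_{i,r}-1|\le\Lambda\quad\text{for all }i,\qquad \Lambda^{-1}\le\sqrt L\,|p_i-p_j|\le\Lambda\quad\text{for all }i\ne j,
\end{equation}
and \emph{strictly} $\Lambda$-admissible if all these inequalities are strict. We fix $\Lambda$ such that $(X_{i,0})$ is $\Lambda/2$-admissible. The goal of this section is the following proposition.

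\begin{proposition}\label{prop:weak}
There exist $c_1,C>0$, a time $t_1\in(0,c_1L^{-1/2}]$ and, on $[0,t_1]$, a $C^1$ curve $p(t)$ of $\Lambda$-admissible configurations, $C^1$ functions $\Gamma_i(t)$ and points $q_i(t)$, with the following properties. If $p(t_1)$ is strictly $\Lambda$-admissible, then $t_1=c_1L^{-1/2}$. With $\cK_i=B(q_i,L^{-2})$, we have
\begin{gather}
|q_i-p_i|\le\frac C{L^2},\qquad\mu\Big(\R^2_+\setminus\bigcup_j\cK_j\Big)\le\frac CL,\qquad\int_{\cK_i}\ln_+\frac{|x-q_i|}\eps\dd\mu\le C,\label{eq:conc}\\
|\mu(\cK_i)-\Gamma_i|\le\frac CL,\qquad\Gamma_i(0)=1,\qquad|\dot\Gamma_i|\le C,\label{eq:Gamma}\\
\dot p_i=\Big(\frac{\Gamma_iL}{2p_{i,r}}+\frac{N-1}4\ln L\Big)e_z+\sum_{j\ne i}K(p_i-p_j)+\cO(1),\qquad|p_i(0)-X_{i,0}|\le M\eps,\label{eq:pdot}\\
\mu_i(\R^2_+\setminus\cK_i)\le C\Big(t+\frac1L\Big).\label{eq:color}
\end{gather}
\end{proposition}

We call $\cK_i$ the \emph{core} of the $i$-th ring. No regularity in time of $q_i$ will be needed.

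\subsection{Bootstrap assumptions}

Let $\theta\in C_c^\infty(B(0,2))$ be equal to $1$ on $B(0,1)$, and let $\Theta(\xi)=\theta(L\xi)\,\xi$. Then $|\Theta|\le C/L$, $|\nabla\Theta|\le C$ and $|\nabla^2\Theta|\le CL$. In the next three lemmas, $p$ is a $C^1$ curve on a subinterval of $[0,t_0]$ such that, for all $i$,
\begin{equation}\label{eq:boot}
p\text{ is $\Lambda$-admissible},\qquad\int\Theta(x-p_i)\dd\mu=0,\qquad\mu\big(\overline B(p_i,L^{-3/2})\big)\ge1-L^{-1/2}.
\end{equation}

\subsection{Expansion of the energy}

\begin{lemma}\label{lem:energy}
Under \eqref{eq:boot}, there are points $q_i$ satisfying \eqref{eq:conc}.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be the restriction of $\mu$ to $B_i=B(p_i,2L^{-3/2})$, let $\lambda_0=\mu-\sum_{i\ge1}\lambda_i$, and let $n_i=|\lambda_i|$. Then $n_0\le NL^{-1/2}$, and $|n_i-1|\le NL^{-1/2}$ for $i\ge1$. By \eqref{eq:rough}, $E=\iint x_rg(x-y)\dd\mu\dd\mu+\cO(1)$, and we split this integral.

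Outside $\bigcup B_i$ we have $g*\mu\le C\sqrt L$. Indeed, the balls $\overline B(p_i,L^{-3/2})$ contribute $\cO(\ln L)$, and \eqref{eq:pot} applies to the rest of $\mu$. So the terms involving $\lambda_0$ are $\cO(1)$. Each pair $(\lambda_i,\lambda_j)$ with $i\ne j$ and $i,j\ge1$ contributes $\frac12\ln L+\cO(1)$. On $B_i\times B_i$ we write $g(\zeta)=L-\ln_+(|\zeta|/\eps)+\ln_+(\eps/|\zeta|)$. By \eqref{eq:pot}, the pair $(\lambda_i,\lambda_i)$ contributes at most
\[
Ln_i\int x_r\dd\lambda_i-\frac12I_i+C,\qquad I_i=\iint\ln_+\frac{|x-y|}\eps\dd\lambda_i\dd\lambda_i .
\]
Now $P\ge\sum_{i\ge1}\int x_r^2\dd\lambda_i$ and $2n_ix_r-x_r^2\le n_i^2$. Moreover $n_i^3\le1+3(n_i-1)+C/L$, and $\sum_{i\ge1}(n_i-1)=-n_0$. Therefore
\[
E-\frac L2P\le\frac{NL}2+\frac{N(N-1)}2\ln L-\frac32Ln_0-\frac12\sum_iI_i+C.
\]
At time $0$, we have $g(x-y)\ge L-C$ for $x,y$ in the same blob, and $2X_{i,0,r}-X_{i,0,r}^2\ge1-C/L$. Hence
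\[
E-\frac L2P\ge\frac{NL}2+\frac{N(N-1)}2\ln L-C.
\]
Since $E$ and $P$ are conserved, we obtain $Ln_0+\sum I_i\le C$.

Choose $q_i\in B_i$ with $\int\ln_+(|x-q_i|/\eps)\dd\lambda_i\le C$. Markov's inequality gives $\lambda_i(B_i\setminus\cK_i)\le C/L$, which proves the second bound in \eqref{eq:conc}. Then
\[
0=\int\Theta(x-p_i)\dd\mu=\mu(\cK_i)(q_i-p_i)+\cO(L^{-2})
\]
proves the first one. In particular $\cK_i\subset B_i$, and the third bound follows.
\end{proof}

Let $\nu_i$ be the restriction of $\mu$ to $\cK_i$, let $m_i=|\nu_i|$ and let $\nu_0=\mu-\sum_{i\ge1}\nu_i$. We have $|\nu_0|\le C/L$ and $m_i=1+\cO(L^{-1/2})$. By \eqref{eq:pot}, $g*\nu_0\le C$. So \eqref{eq:rough} gives, in $S$,
\begin{equation}\label{eq:u}
u=K*\nu_0+\sum_{j=1}^N\Big(K*\nu_j+\frac{g*\nu_j}{2x_r}e_z\Big)+\cO(1).
\end{equation}
We record two consequences. If $x\in S$ and $\min_j|x-p_j|\ge1/L$, then
\begin{equation}\label{eq:far}
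|u(x)-K*\nu_0(x)|\le C+C\sum_j|x-p_j|^{-1}.
\end{equation}
If $|x-p_i|\le3/L$ and $j\ne i$, then $K*\nu_j(x)=K(p_i-p_j)+\cO(1)$ and $g*\nu_j(x)=\frac12\ln L+\cO(1)$. Hence, on $\overline B(p_i,3/L)$,
\begin{equation}\label{eq:near}
u=K*(\nu_0+\nu_i)+\frac{g*\nu_i}{2p_{i,r}}e_z+U_i+\cO(1),\qquad U_i=\sum_{j\ne i}K(p_i-p_j)+\frac{N-1}4(\ln L)\,e_z .
\end{equation}

\subsection{Velocity and circulation of the cores}

\begin{lemma}\label{lem:vel}
Under \eqref{eq:boot}, we have $\displaystyle\dot p_i=\frac{m_iL}{2p_{i,r}}e_z+U_i+\cO(1)$.
\end{lemma}

\begin{proof}
Let $\varphi(x)=\nabla\Theta(x-p_i)$. This matrix is the identity on $\cK_i$ and vanishes outside $B(p_i,2/L)$. Differentiating the constraint in \eqref{eq:boot} gives
\begin{equation}\label{eq:ift}
\Big(\int\varphi\dd\mu\Big)\dot p_i=\int\varphi u\dd(\nu_0+\nu_i),\qquad\text{where}\quad\int\varphi\dd\mu=m_i\,\mathrm{Id}+\cO(1/L).
\end{equation}
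We insert \eqref{eq:near}. For its first term we use \eqref{eq:sym}. The integrand is $\cO(L)$ and vanishes on $\cK_i\times\cK_i$, so the contribution is $\cO(L|\nu_0|)=\cO(1)$. The other terms of \eqref{eq:near} are $\cO(L)$, so their integrals against $\nu_0$ are $\cO(1)$. Finally $\int g*\nu_i\dd\nu_i=m_i^2L+\cO(1)$, by \eqref{eq:pot} and the bound $I_i\le C$. The right-hand side of \eqref{eq:ift} is thus $m_i\big(\frac{m_iL}{2p_{i,r}}e_z+U_i\big)+\cO(1)$. Since it is $\cO(L)$, the lemma follows.
\end{proof}

The next lemma is the one which prevents a ring from feeding another.

\begin{lemma}\label{lem:flux}
Under \eqref{eq:boot}, there are $C^1$ functions $\Gamma_i$ with $m_i\le\Gamma_i\le\mu(B(p_i,3/L))$ and $|\dot\Gamma_i|\le C$.
\end{lemma}

\begin{proof}
Let $V_i=\frac L{2p_{i,r}}-\frac12\ln L\in[L/3,L]$ and $\xi=x-p_i$. On the annulus $e^{-3}\le L|\xi|\le3$ we have $K*\nu_i=m_iK(\xi)+\cO(1)$ and $g*\nu_i=m_i\ln L+\cO(1)$, because $\cK_i\subset B(p_i,CL^{-2})$. By \eqref{eq:near} and Lemma~\ref{lem:vel}, on this annulus,
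\begin{equation}\label{eq:rel}
u-\dot p_i=K*\nu_0+m_i\nabla^\perp\big(\ln|\xi|+V_i\xi_r\big)+\cO(1).
\end{equation}
Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,e^{-4}]$ and to $0$ on $[e^{-3},\infty)$. Set
\[
\chi_i(t,x)=\chi_0\big(V_i^2|\xi|^2e^{2V_i\xi_r}\big)\ \text{ if }V_i|\xi|\le1,\qquad\chi_i(t,x)=0\ \text{ otherwise},\qquad\Gamma_i=\int\chi_i\dd\mu .
\]
The argument of $\chi_0$ is at least $e^{-2}$ when $V_i|\xi|=1$, and at most $e^{-4}$ when $V_i|\xi|\le e^{-3}$. So $\chi_i$ is smooth in $x$, it equals $1$ on $\cK_i$, and its gradient is supported in the annulus, where $\mu=\nu_0$. Moreover $|\nabla\chi_i|\le CL$ and $|\nabla^2\chi_i|\le CL^2$.

By construction, $\nabla\chi_i$ is orthogonal to the second term on the right of \eqref{eq:rel}. By Lemma~\ref{lem:vel}, $|\dot V_i/V_i|\le C|\dot p_{i,r}|\le C\sqrt L$. Hence
\[
\dot\Gamma_i=\int\nabla\chi_i\cdot\Big(u-\dot p_i+\frac{\dot V_i}{V_i}\xi\Big)\dd\nu_0=\int\nabla\chi_i\cdot\big(K*\nu_0+\cO(1)\big)\dd\nu_0 .
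\]
By \eqref{eq:sym}, this is $\cO(L^2|\nu_0|^2+L|\nu_0|)=\cO(1)$.
\end{proof}

\subsection{Bootstrap argument and proof of Proposition~\ref{prop:weak}}

Let $p_i(0)$ be the center of mass of $\mu_i(0)$, so that \eqref{eq:boot} holds at $t=0$ and $\Gamma_i(0)=1$. Wherever \eqref{eq:boot} holds, the matrix in \eqref{eq:ift} is invertible. By the implicit function theorem, the constraint $\int\Theta(x-p_i)\dd\mu=0$ then has a unique local $C^1$ continuation.

Let $t_1\le c_1L^{-1/2}$ be the supremum of the times up to which the curve so obtained exists and satisfies \eqref{eq:boot}. Since $|\dot p|\le CL$ and the conditions \eqref{eq:boot} are closed, the curve extends to $[0,t_1]$ and satisfies them there. The three lemmas give \eqref{eq:conc}, \eqref{eq:Gamma} and \eqref{eq:pdot}, with constants independent of $c_1$. In particular, if $c_1$ is small enough,
\[
\mu\big(B(p_i,CL^{-2})\big)\ge1-Ct_1-\frac CL\ge1-\frac12L^{-1/2}.
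\]
As the velocity is bounded, the last condition in \eqref{eq:boot} persists slightly after $t_1$. So if $p(t_1)$ is strictly admissible, then $t_1=c_1L^{-1/2}$. This also shows that $t_1>0$.

It remains to prove \eqref{eq:color}. So far we know that each core carries the right amount of vorticity, but not that this vorticity comes from the right blob. Let
\[
A_i(t)=\{x\in\supp\mu(0):\Phi_t(x)\in\cK_i(t)\}.
\]

\begin{lemma}\label{lem:exchange}
There is $c_2>0$ such that $\mu(0)\big(A_i(s)\cap A_j(s')\big)\le C/L$ whenever $i\ne j$, $0\le s\le s'\le t_1$ and $s'-s\le c_2/L$.
\end{lemma}

\begin{proof}
Choose $n\in\{e_z,e_r\}$ such that $|(p_i(s)-p_j(s))\cdot n|\ge1/(2\Lambda\sqrt L)$. By the pigeonhole principle, there is a number $a$ between $p_i(s)\cdot n$ and $p_j(s)\cdot n$ such that
\[
|p_l(s)\cdot n-a|\ge5\ell\quad\text{for all }l,\qquad\ell=\frac1{20N\Lambda\sqrt L}.
\]
Let $\phi(t,x)=\big(x-\frac L2(t-s)e_z\big)\cdot n-a$. By \eqref{eq:Gamma} and \eqref{eq:pdot}, $|\dot p_l-\frac L2e_z|\le C\sqrt L$. So for $c_2$ small, $|\phi(t,p_l(t))|\ge4\ell$ on $[s,s']$, and the set $\mathcal J$ of indices for which $\phi(t,p_l(t))>0$ does not depend on $t$. Exactly one of $i$ and $j$ belongs to $\mathcal J$. By \eqref{eq:conc} and \eqref{eq:Gamma},
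\begin{equation}\label{eq:ahead}
\mu(t)\big(\{\phi(t,\cdot)>b\}\big)=\sum_{l\in\mathcal J}\Gamma_l(s)+\cO(1/L)\qquad\text{for }t\in[s,s'],\ b\in[-\ell,2\ell].
\end{equation}

We apply Proposition~\ref{prop:barrier} with $\nu=\nu_0$ and $m=\Delta=C/L$. Since $\partial_t\phi\le0$, \eqref{eq:far} allows us to take $w=C\sqrt L$. The left-hand side of \eqref{eq:cond} is at most $C(c_2+\sqrt{c_2})L^{-1/2}$, which is less than $\ell$ for $c_2$ small. Therefore the sets
\[
A(t)=\{x\in\supp\mu(0):\phi(t,\Phi_t(x))>\beta(t)\}
\]
decrease with $t$, and $\mu(0)(A(s)\setminus A(s'))\le C/L$ by \eqref{eq:ahead}. If $j\in\mathcal J$, then $A_i(s)\cap A_j(s')$ is contained in $A(s')\setminus A(s)$, which is empty. If $i\in\mathcal J$, it is contained in $A(s)\setminus A(s')$.
\end{proof}

With \eqref{eq:conc}, the lemma gives $\mu(0)(A_i(s)\setminus A_i(s'))\le C/L$ for $s'-s\le c_2/L$. At time $0$, the mass of $\mu_i$ outside $\cK_i$ is at most $C/L$. Cutting $[0,t]$ into at most $1+Lt/c_2$ such intervals yields \eqref{eq:color}. This completes the proof of Proposition~\ref{prop:weak}.

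\section{Equation of the motion}\label{sec:motion}

For $\tau=Lt\in[0,Lt_1]$, set
\[
y_i(\tau)=\sqrt L\Big(p_i(t)-e_r-\Big(\frac L2+\frac{N-1}4\ln L\Big)te_z\Big),\qquad a_i(\tau)=\sqrt L\,(\Gamma_i(t)-1).
\]
Both $y_{i,r}$ and $a_i$ are bounded. Expanding $\Gamma_i/p_{i,r}$ in \eqref{eq:pdot}, we obtain
\begin{equation}\label{eq:y}
y_i'=\sum_{j\ne i}K(y_i-y_j)-\frac12(y_{i,r}-a_i)e_z+\cO(L^{-1/2}),\qquad a_i'=\cO(L^{-1/2}),\qquad a_i(0)=0.
\end{equation}

\subsection{Limiting trajectories}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose $\Lambda$ such that $(e_r+L^{-1/2}\widetilde Y_i(\tau))_i$ is $\Lambda/2$-admissible for all $\tau\in[0,T]$. For $\tau\le\min(T,Lt_1)$ we have $a_i=\cO(L^{-1/2})$, so $(y_i)$ solves \eqref{eq:Yn} up to an error $\cO(L^{-1/2})$. Since $|K(x)-K(y)|=|x-y|/(|x||y|)$, Gronwall's lemma gives $|y_i-\widetilde Y_i|\le CL^{-1/2}$. In particular $p$ stays strictly admissible, and Proposition~\ref{prop:weak} shows that $Lt_1>T$.

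In the same way, $\sqrt L(X_i-e_r-\frac L2te_z)$ solves \eqref{eq:Yn} up to $\cO(L^{-1/2})$ as long as $(X_i)$ is $\Lambda$-admissible. So it exists for $\tau\in[0,T]$ and stays within $CL^{-1/2}$ of $\widetilde Y_i$. Consequently
\begin{equation}\label{eq:pZ}
|p_i(t)-Z_i(t)|\le\frac CL\qquad\text{for }t\in[0,T/L].
\end{equation}
Together with \eqref{eq:conc} and \eqref{eq:color}, this proves the first estimate of the theorem and locates $q_i$.

In the second estimate, the integral over $\cK_i$ is bounded by \eqref{eq:conc}. By \eqref{eq:rough} and the bound on the density, $|u|\le C/\eps$ in $S$. So the logarithm is at most $CL$ on $\supp\mu(t)$, and \eqref{eq:color} bounds the remaining integral.
\end{proof}

\subsection{Two rings}\label{sec:two}

\begin{proof}[Proof of Theorem~\ref{thm:two}(i)]
For $N=2$, we can choose $\Lambda$ as above for all $\tau\ge0$ at once. Let $y=y_1-y_2$, $a=a_1-a_2$ and
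\[
h_a(y)=2\ln|y|+\frac14(y_r-a)^2,
\]
so that $\mathcal C$ is a level set of $h_0$. By \eqref{eq:y}, $y'=\nabla^\perp h_a(y)+\cO(L^{-1/2})$. Hence the derivatives of $a$, of $h_a(y)$ and of $y_{1,r}+y_{2,r}$ are all $\cO(L^{-1/2})$. For $\tau\le\min(c\sqrt L,Lt_1)$, the quantities $a$, $h_0(y)$ and $y_{1,r}+y_{2,r}$ therefore stay within $Cc$ of their initial values.

The map $h_0:\R^2\setminus\{0\}\to\R$ is proper. So if $c<c_1$ is small enough, $y$ stays within distance $\delta$ of $\mathcal C$ and $p$ stays strictly admissible. It follows that $Lt_1>c\sqrt L$. The angular velocity of $y$ is
\[
\frac{y^\perp\cdot y'}{|y|^2}=\frac{2+\frac12y_r(y_r-a)}{|y|^2}+\cO(L^{-1/2}),
\]
which lies between two positive constants for $c$ small. The bound on the mass follows from \eqref{eq:conc} and \eqref{eq:color}.
\end{proof}

\section{Strong localization}\label{sec:strong}

\subsection{Strong localization along the trajectories}

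\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We keep the setting of Section~\ref{sec:limit}. Let $\ell=R(\ln L)/L$, with $R\ge1$ to be chosen, and let $t\le T/L$. Let $x_0$ satisfy $|x_0-p_j(s)|\ge10\ell$ for all $j$ and all $s\in[0,t]$. By \eqref{eq:pZ}, it suffices to show that $x_0\notin\supp\mu(t)$.

We apply Proposition~\ref{prop:barrier} on $[0,t]$ with
\[
\phi(x)=3\ell-\sqrt{\ell^2+|x-x_0|^2},\qquad\nu=\nu_0,\qquad m=\frac CL .
\]
The set $\{\phi\ge-\ell\}$ lies in $B(x_0,4\ell)$, which meets neither the cores nor $\supp\mu(0)$. So we may take $\Delta=0$ and, by \eqref{eq:far}, $w(s)=C+C\sum_j|x_0-p_j(s)|^{-1}$.

The rings pass by $x_0$ quickly, since $L/4\le\dot p_{j,z}\le L$. Using $p_{j,z}$ as the variable of integration and $|x_0-p_j|\ge\max(|x_{0,z}-p_{j,z}|,1/L)$, we get $\int_0^tw\le C(\ln L)/L$, with $C$ independent of $R$. Also $4mt/\ell\le C/L$. Hence \eqref{eq:cond} holds if $R$ is large enough. All particles then satisfy $\phi<\ell$ at time $t$, whereas $\phi(x_0)=2\ell$.
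\end{proof}

\subsection{Strong localization in both directions}

We now follow each ring through the weighted center
\[
b_i(t)=\frac{\int\sqrt{x_r}\,x\dd\mu_i}{\int\sqrt{x_r}\dd\mu_i}.
\]
With this weight, the orientation of a non-circular core does not appear in the velocity of $b_i$. Theorems~\ref{thm:tail} and~\ref{thm:two}(ii) will both follow from the next proposition.

\begin{proposition}\label{prop:strong}
There is an absolute constant $c_0>0$ such that the following holds for $\eps$ small enough, depending only on $N$, $M$ and $\Lambda$. Let $\rho,D,t_2$ satisfy
\begin{equation}\label{eq:param}
\sqrt\eps\le\rho\le\frac1L,\qquad\max\Big(\cD^\eps,\frac{L^2\eps}\rho\Big)\le D\le L^{1/4},\qquad t_2\le\min\Big(\frac{c_0L\rho^2}D,\frac1{L^{7/4}\rho}\Big).
\end{equation}
If $(b_i(t))_i$ is $\Lambda$-admissible on $[0,t_2]$, then $\supp\mu_i(t)\subset B(b_i(t),\rho/2)$ for all $i$ and all $t\in[0,t_2]$.
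\end{proposition}

Set $\iota=40\rho D/L$ and $\eta=DL^{-3/4}$. By \eqref{eq:param},
\begin{equation}\label{eq:iota}
40L\eps\le\iota\le\rho,\qquad L\iota+L^2\iota t_2\le80\eta,\qquad\eta\le L^{-1/2}.
\end{equation}
We work on the largest interval $[0,t_3]\subset[0,t_2]$ on which
\begin{equation}\label{eq:boot2}
\supp\mu_i\subset\overline B(b_i,\rho)\quad\text{and}\quad\int|x-b_i|\dd\mu_i\le\iota\qquad\text{for all }i.
\end{equation}
These conditions hold at $t=0$. Lemmas~\ref{lem:moment} and~\ref{lem:closed} improve both of them, so that $t_3=t_2$ by continuity and the proposition follows.

We fix $i$ and write $b=b_i$, $r=b_{i,r}$, $\xi=x-b$ and $W(t)=\cW(\mu_i(t))$, with $\cW$ as in \eqref{def:D}. Note that $W(0)=\cO(1)$ and $W(t)=\cO(L)$. Let
\[
u^e=\sum_{j\ne i}\int k(\cdot,y)\dd\mu_j(y),\qquad v=\sum_{j\ne i}k(b_i,b_j),\qquad A=\sum_{j\ne i}\nabla_xk(b_i,b_j).
\]
By \eqref{eq:der}, $|v|\le C\sqrt L$, $|A|\le CL$ and, for $|\xi|\le\rho$,
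\begin{equation}\label{eq:ext}
u^e=v+A\xi+\cO(L\iota+L^{3/2}|\xi|^2),\qquad\nabla u^e=A+\cO\big(L^{3/2}(\iota+|\xi|)\big).
\end{equation}
Since $\div_x(x_rk)=0$, the trace of $A$ is $-v_r/r$. So there is a symmetric matrix $Q$, depending linearly on $A$, such that
\begin{equation}\label{eq:Q}
A\xi=(Q\xi)^\perp-\frac{v_r}{2r}\xi .
\end{equation}

We first show that the energy of the core changes only through the stretching of the ring.

\begin{lemma}\label{lem:adiab}
On $[0,t_3]$ we have
\[
W=W(0)+\frac12\ln\frac r{r(0)}+\cO(\eta)\qquad\text{and}\qquad\dot b=v+Ve_z+\cO(\eta),
\]
where $\displaystyle V=\frac1{2r}\Big(L+W(0)+\frac12\ln\frac r{r(0)}+\ln(8r)-\frac12\Big)$.
\end{lemma}

\begin{proof}
In this proof, all double integrals are taken against $\mathrm d\mu_i(x)\dd\mu_i(y)$.

\emph{Velocity.} Differentiating $\int\sqrt{x_r}\,\xi\dd\mu_i=0$ gives
\[
\dot b\int\sqrt{x_r}\dd\mu_i=\int\sqrt{x_r}\Big(u+\frac{u_r}{2x_r}\xi\Big)\dd\mu_i .
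\]
We write $u=u^e+\int k(\cdot,y)\dd\mu_i(y)$ and use \eqref{eq:k}. After symmetrization, the first term of \eqref{eq:k} contributes
\[
\iint\Big(\sqrt{y_r}K(\zeta)+\frac{\sqrt{y_r}}{2x_r}K_r(\zeta)\xi\Big)=\frac1{4\sqrt r}\iint\big(K_r(\zeta)\zeta-\zeta_rK(\zeta)\big)+\cO(\iota)=\frac{e_z}{4\sqrt r}+\cO(\iota),
\]
because $K_r(\zeta)\zeta-\zeta_rK(\zeta)=e_z$ identically. The rest of $u$ is $\cO(L)$ by \eqref{eq:pot}. In its contribution we may therefore replace $x_r$ by $r$ and drop the term in $\xi$, at the cost of $\cO(L\iota)$. Using \eqref{eq:ext} and $|\zeta|g(\zeta)\le L|\zeta|+\eps$, we obtain
\begin{equation}\label{eq:bdot}
\dot b=v+\frac1{2r}\Big(L+W+\ln(8r)-\frac12\Big)e_z+\cO(L\iota).
\end{equation}
In particular $|\dot b|\le CL$ and $|\dot r|\le C\sqrt L$. As this holds for every ring, \eqref{eq:der} gives $|\dot Q|\le CL^{5/2}$.

\emph{Energy.} Let $E_i=\iint G$. By \eqref{eq:G},
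\begin{equation}\label{eq:Ei}
E_i=r\big(L+W+\ln(8r)-2\big)+\cO(L\iota).
\end{equation}
The field of $\mu_i$ does not change $E_i$. So by \eqref{eq:dG},
\[
\dot E_i=2\iint u^e(x)\cdot\nabla_xG=\iint\frac{u^e_r(x)}{x_r}(G+G_1)-\iint G_1\frac{(u^e(x)-u^e(y))\cdot\zeta}{|\zeta|^2}.
\]
We insert \eqref{eq:ext} and \eqref{eq:Q}, and use $G_1=r+\cO(|x-b|+|y-b|)$ and $-(Q\zeta)^\perp\cdot\zeta=Q\zeta\cdot\zeta^\perp$. This gives
\begin{equation}\label{eq:Edot}
\dot E_i=\frac{v_r}rE_i+\frac32v_r+r\iint Q\zeta\cdot K(\zeta)+\cO(L^2\iota).
\end{equation}
The last integral can be of order $L$, but it is almost a time derivative. Indeed, let $\mathcal Q=\int\xi\cdot Q\xi\dd\mu_i$, which is $\cO(L\rho\iota)=\cO(\iota)$. Since $u-K*\mu_i-\dot b=\cO(L)$ on $\supp\mu_i$, \eqref{eq:sym} gives
\[
\dot{\mathcal Q}=2\int Q\xi\cdot(u-\dot b)\dd\mu_i+\int\xi\cdot\dot Q\xi\dd\mu_i=\iint Q\zeta\cdot K(\zeta)+\cO(L^2\iota).
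\]
Combining this with \eqref{eq:Edot} and $\dot r=v_r+\cO(L\iota)$, we get
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac{E_i}r-\frac32\ln r-\mathcal Q\Big)=\cO(L^2\iota).
\]
By \eqref{eq:Ei} and \eqref{eq:iota}, integration in time yields the formula for $W$. The formula for $\dot b$ then follows from \eqref{eq:bdot}.
\end{proof}

The next lemma adapts to a stretched core the estimate of the far part of the vorticity in \cite[Theorem 1.2]{Meyer}. It uses the Riesz rearrangement inequality \cite[Theorem 3.7]{LL} in the form $\cW(\sigma)\le\cW(\sigma^*)$, valid for bounded, compactly supported $\sigma\ge0$.

\begin{lemma}\label{lem:moment}
On $[0,t_3]$ we have $\int|x-b|\dd\mu_i\le\frac{37}{40}\iota$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:adiab}, $W\ge-C$. With \eqref{eq:pot}, this gives a point $q\in\supp\mu_i$ such that $\int\ln_+(|x-q|/\eps)\dd\mu_i\le C$. Let $R\ge e$ be a large constant, so that $\mu_i(B(q,R\eps/2))\ge1/2$. Then $|q-b|\le2\iota+R\eps\le3\iota$. Let $\nu'$ be the restriction of $\mu_i$ to $B(q,R\eps)$, and set
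\[
\nu''=\mu_i-\nu',\qquad m=|\nu''|,\qquad\mathcal I=\int\ln\frac{|x-q|}\eps\dd\nu''\ge m\ln R .
\]
In this proof the constants $C$ and $C_1$ do not depend on $R$.

If $|x-q|\ge R\eps$ and $|y-q|<R\eps/2$, then $|x-y|\ge|x-q|/2$. So for such $x$, by \eqref{eq:pot},
\[
\int\ln\frac\eps{|x-y|}\dd(2\nu'+\nu'')(y)\le C_1-\ln\frac{|x-q|}\eps .
\]
Integrating against $\nu''$, we obtain
\begin{equation}\label{eq:W1}
W\le\cW(\nu')+C_1m-\mathcal I .
\end{equation}

We now compare $\nu'$ with $\sigma=\sigma_i$. Let $a=q_r/r(0)$ and $\lambda=1+CR\eps$. The density of $\mu_i(t)$ at $\Phi_t(x)$ is $\Phi_t(x)_r\,\sigma(x)/\int y_r\sigma\dd y$, so that of $\nu'$ is at most $\lambda a\sigma(x)$. Since $\Phi_t$ preserves $x_r\dd x$, it multiplies by at most $\lambda^2/a$ the area of any subset of $\supp\sigma$ which it sends into $B(q,R\eps)$. Consequently
\[
(\nu')^*(x)\le\bar\sigma(x):=\lambda a\,\sigma^*(\sqrt a\,x/\lambda).
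\]
The function $\bar\sigma$ has mass $\lambda^3$, is bounded by $C\eps^{-2}$, and is supported in $B(0,C\eps)$. Hence
\[
|\cW(\bar\sigma)-\cW((\nu')^*)|\le C\|\bar\sigma-(\nu')^*\|_{L^1}=C(\lambda^3-1+m).
\]
By scaling, $\cW(\bar\sigma)=\lambda^6\big(\cW(\sigma^*)+\ln(\sqrt a/\lambda)\big)$. Moreover $\cW(\sigma^*)=\cO(1)$, and $\cW(\sigma^*)\le\cW(\sigma)+D\le W(0)+D+C\eps$. By the Riesz inequality, after increasing $C_1$,
\begin{equation}\label{eq:W2}
\cW(\nu')\le W(0)+\frac12\ln\frac r{r(0)}+D+C_1m+C(\iota+R\eps).
\end{equation}
We fix $R$ with $\ln R\ge4C_1$. Then \eqref{eq:W1}, \eqref{eq:W2} and Lemma~\ref{lem:adiab} give $\mathcal I\le D+\mathcal I/2+C\eta$, hence $\mathcal I\le3D$.

On $\supp\nu''$ we have $e\eps\le|x-q|\le2\rho$. The function $s/\ln(s/\eps)$ increases for $s\ge e\eps$, and $\ln(2\rho/\eps)\ge L/2$. Therefore
\[
\int|x-q|\dd\mu_i\le R\eps+\frac{4\rho}L\mathcal I\le R\eps+\frac{12\rho D}L .
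\]
Since $|b-q|\le2\int|x-q|\dd\mu_i$, we conclude that $\int|x-b|\dd\mu_i\le3R\eps+36\rho D/L\le37\rho D/L$.
\end{proof}

\begin{lemma}\label{lem:closed}
If $c_0$ is small enough, then $\supp\mu_i\subset B(b,\rho/2)$ on $[0,t_3]$.
\end{lemma}

\begin{proof}
Let $\nu$ be the restriction of $\mu_i$ to $\{|\xi|\ge e^{-6}\rho\}$. Its mass is at most $m:=e^6\iota/\rho$. All pointwise estimates below are on the annulus $\mathcal A=\{e^{-5}\rho\le|\xi|\le\rho\}$.

\emph{The relative velocity.} We have
\[
u-u^e-K*\nu-k(x,b)=\int\big(k(x,y)-k(x,b)\big)\dd(\mu_i-\nu)(y)+\int\big(k(x,y)-K(x-y)-k(x,b)\big)\dd\nu(y).
\]
The first integral is $\cO_*(\iota/\rho^2)$ by \eqref{eq:der}. The second one is $\cO_*(g*\nu+m/\rho)=\cO_*(\iota/\rho^2)$, by \eqref{eq:rough}, \eqref{eq:pot} and $L\le1/\rho$. Since $\iota/\rho^2\ge D=L^{3/4}\eta$, errors $\cO(\eta)$ are also $\cO_*(\iota/\rho^2)$ for small $\eps$. By \eqref{eq:ext}, \eqref{eq:Q} and Lemma~\ref{lem:adiab},
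\begin{equation}\label{eq:rel2}
u-K*\nu-\dot b=k(x,b)-Ve_z+(Q\xi)^\perp-\frac{\dot r}{2r}\xi+\cO_*\Big(\frac\iota{\rho^2}\Big)+\cO(L^{3/2}\rho^2).
\end{equation}

\emph{The stream function.} Define
\[
\psi(t,\xi)=-\frac1rG(b+\xi,b)+V\Big(\xi_r+\frac{\xi_r^2}{2r}\Big)+\frac12\xi\cdot Q\xi+\frac32\ln r+\ln\frac8\rho-2 .
\]
We have $0\le V\rho\le\frac12+o(1)$ and $|Q|\rho^2=o(1)$. So by \eqref{eq:G} and \eqref{eq:der},
\begin{equation}\label{eq:psi}
\Big|\psi-\ln\frac{|\xi|}\rho\Big|\le1,\qquad|\nabla\psi|\le\frac{C_*}\rho,\qquad|\nabla^2\psi|\le\frac{C_*}{\rho^2}.
\end{equation}
By the definition of $k$, the first three terms on the right of \eqref{eq:rel2} add up to $\frac r{x_r}\nabla^\perp\psi+\cO(L\rho^2)$.

The fourth term is compensated by the time derivative of $\psi$ at fixed $\xi$. Indeed, by homogeneity, $\frac1rG(b+\xi,b)=G(e_r+\xi/r,e_r)$. Using \eqref{eq:dG} and the bounds $|\dot r|\le C\sqrt L$, $|\dot V|\le CL^{3/2}$, $|\dot Q|\le CL^{5/2}$, we find
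\[
\partial_t\psi=\Big(-1+\frac32\Big)\frac{\dot r}r+\cO(L^{3/2}\rho),\qquad\xi\cdot\nabla\psi=1+\cO(L\rho).
\]
Altogether,
\begin{equation}\label{eq:drift}
\big|\partial_t\psi+(u-K*\nu-\dot b)\cdot\nabla\psi\big|\le C_*\frac\iota{\rho^3}+CL^{3/2}\rho .
\end{equation}

\emph{The barrier.} Fix a smooth function $\vartheta$, equal to $-2$ on $(-\infty,-3]$ and to $3$ on $[-2,\infty)$. Let $\ell=c_3\rho$ and $\phi(t,x)=\ell\,\vartheta(\psi(t,x-b))$ on $\mathcal A$. By \eqref{eq:psi}, $\phi=-2\ell$ for $|\xi|\le e^{-4}\rho$ and $\phi=3\ell$ for $|\xi|\ge\rho/2$, and we extend $\phi$ to $\R^2$ by these constants. If the absolute constant $c_3$ is small, then $|\nabla\phi|\le1$ and $|\nabla^2\phi|\le1/\ell$.

The layer $\Sigma_t$ lies in $\mathcal A$, where $\mu=\nu$. By \eqref{eq:drift}, assumption (a) of Proposition~\ref{prop:barrier} holds on $[0,t_3]$ with $w=\ell(C_*\iota/\rho^3+CL^{3/2}\rho)$. Assumption (b) holds with $\Delta=0$, because $\phi(0,\cdot)=-2\ell$ on $\supp\mu_i(0)$ and $\phi=3\ell$ on the other blobs at all times. By \eqref{eq:param}, the left-hand side of \eqref{eq:cond} is at most
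\[
\ell\,t_2\Big(C_*\frac{D}{L\rho^2}+CL^{3/2}\rho\Big)\le\ell\big(C_*c_0+CL^{-1/4}\big),
\]
which is less than $\ell$ if $c_0$ is a small absolute constant. Thus $\phi<\ell$ on $\supp\mu_i(t)$, and so $|\xi|<\rho/2$ there.
\end{proof}

This completes the proof of Proposition~\ref{prop:strong}. Note that \eqref{eq:boot2} and Lemma~\ref{lem:adiab} hold on all of $[0,t_2]$.

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
In the normalized variables, the hypothesis implies $T\cD^\eps\le c_0$. Take $\Lambda$ as in Section~\ref{sec:limit}, $\rho=1/L$ and $D=c_0/T$. Let $t_2\le T/L$ be the largest time up to which $(b_i)$ is $\Lambda$-admissible. Then \eqref{eq:param} holds, so $\supp\mu_i\subset B(b_i,1/(2L))$ on $[0,t_2]$. By Theorem~\ref{thm:main}(i), this ball meets $B(Z_i,C/L)$. Hence $|b_i-Z_i|\le C/L$ and $(b_i(t_2))$ is strictly admissible. It follows that $t_2=T/L$, which proves the theorem.
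\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(ii)]
Take $\Lambda$ as in Section~\ref{sec:two}, $\rho=\eps^\kappa$ and $D=L^2\eps^{3\kappa}$. Let $t_2\le\eps^{-\alpha}$ be the largest time up to which $(b_1,b_2)$ is $\Lambda$-admissible. Since $\alpha<\kappa\le1/4$, \eqref{eq:param} holds, and $\supp\mu_i\subset B(b_i,\eps^\kappa/2)$ on $[0,t_2]$.

We now set $y_i=\sqrt L(b_i-e_r)$ and $y=y_1-y_2$. By \eqref{eq:Ei}, Lemma~\ref{lem:adiab} and \eqref{eq:G}, uniformly on $[0,t_2]$,
\begin{gather*}
E_i=Lb_{i,r}+\cW(\mu_i(0))+\ln8-2+o(1),\qquad\iint G\dd\mu_1\dd\mu_2=\ln\frac{8\sqrt L}{|y|}-2+o(1),\\
P=b_{1,r}^2+b_{2,r}^2+\cO(\rho).
\end{gather*}
The conservation of $P$ shows that $y_{1,r}+y_{2,r}$ is constant up to $o(1)$. The conservation of $E-\frac L2P$ shows the same for
\[
2\ln|y|+\frac12(y_{1,r}^2+y_{2,r}^2)=h_0(y)+\frac14(y_{1,r}+y_{2,r})^2 .
\]
So $y$ stays within distance $o(1)$ of $\mathcal C$, and $(b_1,b_2)$ stays strictly admissible. Hence $t_2=\eps^{-\alpha}$, which in the time variable of the theorem is more than required. Finally, \eqref{eq:rough} and Lemma~\ref{lem:adiab} give $y'=\nabla^\perp h_0(y)+o(1)$. The angular velocity is then estimated as in Section~\ref{sec:two}, and we take $p_i=b_i$.
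\end{proof}

\begin{remark}\label{rem:sharp}
Let $N=1$ and let the core be a circular patch of radius $a\eps$ in the normalized variables. Then $W(0)=\frac14-\ln a+o(1)$, and Lemma~\ref{lem:adiab} gives Kelvin's formula
\[
\dot b=\frac1{2r(0)}\Big(\ln\frac{8r(0)}{a\eps}-\frac14\Big)e_z+o(1)\qquad\text{on }[0,T/L].
\]
Two patches with the same center and radii $a\eps$ and $a\eps/2$ therefore have, at time $T/L$, centers at distance $(T\ln2+o(1))/(2L)$. By \eqref{eq:boot2} with $\iota=\cO(L^{-2})$, each is concentrated within $o(1/L)$ of its center. Both satisfy \eqref{hyp} for $a$ small and $M_0$ large. So no trajectory independent of the profile can replace the radius $C/|\ln\eps|$ by $o(1/|\ln\eps|)$ in Theorem~\ref{thm:main}(i).
\end{remark}

\end{document}
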